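\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin={25mm,25mm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\renewcommand{\a}{\alpha}
\newcommand{\f}{\varphi}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Gorenstein quasi-invariants and Baker--Akhiezer configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Any arrangement of non-isotropic hyperplanes with positive integer multiplicities has a ring of quasi-invariants. We prove that this ring is Gorenstein exactly when the arrangement admits the Baker--Akhiezer function of Chalykh and Veselov, and that this happens exactly for real locus configurations.

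We also classify these arrangements in rank at least three. The irreducible ones are the Coxeter arrangements with invariant multiplicities and the two deformations of root systems found by Chalykh, Feigin and Veselov.
\end{abstract}

\maketitle

\section{Introduction}

Let $\A$ be a finite set of hyperplanes in $\C^N$ with non-isotropic normals, and let $m$ assign a positive integer $m_H$ to each $H\in\A$. A polynomial is {\it quasi-invariant} if its normal derivatives of orders $1,3,\ldots,2m_H-1$ vanish on every $H\in\A$. These polynomials form a ring $Q_m$, which goes back to Chalykh and Veselov \cite{CV}. If $(\A,m)$ admits a so-called Baker--Akhiezer function, then $Q_m$ is realised as a ring of quantum integrals of a Calogero--Moser operator. Such a function exists for every Coxeter arrangement with an invariant multiplicity \cite{CV}, \cite{CSV}.

In the Coxeter case the ring $Q_m$ is Gorenstein. This was conjectured by Feigin and Veselov \cite{FV} and proved by Etingof and Ginzburg \cite{EG}, see also \cite{BEG}. Berest and Chalykh extended the Cohen--Macaulay property to complex reflection groups \cite{BC}. Abe, Enomoto, Feigin and Yoshinaga then used it to prove freeness of reflection multiarrangements \cite{AEFY}. All these results start from a reflection group, although the definition of $Q_m$ needs none. One would like to know for which arrangements such a theory of quasi-invariants exists.

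Reflection arrangements are not the only ones. Chalykh, Feigin and Veselov found two more series with a Baker--Akhiezer function, the deformed root systems $A_N(k)$ and $C_N(n,l)$ \cite{CFV98}. In \cite{CFV} they placed these series in the class of {\it locus configurations}, which give algebraically integrable Schr\"odinger operators and, in the real case, wave equations satisfying Huygens' principle. They also raised the problem of classifying these configurations. To our knowledge it has remained open in every rank greater than two, even for real configurations; see \cite{Ch}, \cite{BC2} for later accounts.

More is known on the plane. Planar locus configurations are given by Wronskians of trigonometric functions \cite{BL}, \cite{CFV}, and real examples were constructed by Muller \cite{Mu}. Feigin and Johnston \cite{FJ} studied planar arrangements in which at most one multiplicity exceeds $1$. They found all those with a Baker--Akhiezer function and showed that these are exactly the ones with Gorenstein quasi-invariants. Quasi-invariants of deformed root systems were studied in \cite{FV2}, \cite{SV}, \cite{ERF}.

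In this paper we solve the classification problem for real locus configurations and for Baker--Akhiezer configurations in all ranks $N\ge3$. We first show that for any $(\A,m)$ the following are equivalent (Theorem \ref{equiv}):
\begin{enumerate}
\item the Baker--Akhiezer function exists;
\item $Q_m$ is a finitely generated Gorenstein algebra;
\item $(\A,m)$ is a real locus configuration, up to a complex orthogonal transformation.
\end{enumerate}
We then prove that an irreducible configuration of rank $N\ge3$ with these properties is one of
\begin{equation}\label{list}
\text{a Coxeter arrangement with invariant multiplicity},\qquad A_N(k),\qquad C_N(n,l)
\end{equation}
(Theorem \ref{main}). Thus the examples known since the 1990s are all there are, and the theorem of Etingof and Ginzburg has a converse up to two explicit series. Components of rank two are strongly constrained by our results, but we do not obtain a closed list of them. Non-real locus configurations are not considered.

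The key step is in Section \ref{planar}. A winding number argument shows that a real locus configuration remains one when all multiplicities are lowered by $1$. This forces every hyperplane of maximal multiplicity to be a mirror of the whole configuration. In Section \ref{three} we settle rank three by spherical geometry, and in Section \ref{higher} we pass to arbitrary rank. Section \ref{gor} deals with the Gorenstein property.

\section{Preliminaries on quasi-invariants and locus configurations}

Let $V=\C^N$ carry the standard bilinear form $(\cdot,\cdot)$, and let $S=\C[x_1,\ldots,x_N]$. A {\it configuration} $(\A,m)$ is a finite set of linear hyperplanes with non-isotropic normals, together with positive integer multiplicities. We put $m_H=0$ for $H\notin\A$. The unit normals $\pm\a_H$ are called {\it roots}, and $s_H$ is the orthogonal reflection in $H$.

The {\it rank} is the dimension of the span of the roots. A configuration is {\it irreducible} if its roots cannot be split into two non-empty mutually orthogonal sets. It is {\it real} if an orthogonal transformation takes all roots into $\R^N$. We identify configurations related by an isometry of the spans of their roots. The roots lying in a given subspace form a {\it subconfiguration}, and a subconfiguration of rank two is called a {\it plane}.

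A hyperplane $H\in\A$ is a {\it mirror} if $s_H$ preserves $m$. This holds if and only if $H$ is a mirror of every plane containing $\a_H$. A real configuration consisting of mirrors is a Coxeter arrangement with an invariant multiplicity, and we call it {\it Coxeter}. A hyperplane is {\it light} if $m_H=1$ and {\it heavy} if $m_H\ge2$. We write $m^{(j)}=\max(m-j,0)$ and regard it as a configuration on its support.

A function holomorphic near a generic point of $H$ is {\it quasi-invariant at $H$} if its derivatives $\partial_{\a_H}^{2s-1}$, $1\le s\le m_H$, vanish on $H$. The ring $Q_m\subseteq S$ consists of the polynomials which are quasi-invariant at all $H\in\A$. Put $\delta(x)=\prod_{H}(\a_H,x)^{m_H}$. A {\it Baker--Akhiezer function} is a function
$$
\Psi(\lambda,x)=(\delta(\lambda)+\ldots)\,e^{(\lambda,x)}
$$
which is quasi-invariant in $\lambda$ at all $H\in\A$. The dots stand for a polynomial in $\lambda$ of lower degree, with coefficients depending on $x$.

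Consider the following identities, for all $H\in\A$, $x\in H$ and $1\le s\le m_H$:
\begin{align}
\sum_{K\ne H}m_K\frac{(\a_H,\a_K)^{2s-1}}{(\a_K,x)^{2s-1}}&=0,\label{St}\\
\sum_{K\ne H}m_K(m_K+1)\frac{(\a_H,\a_K)^{2s-1}}{(\a_K,x)^{2s+1}}&=0.\label{locus}
\end{align}
A {\it locus configuration} is one which satisfies \eqref{locus}. Taking logarithms, one sees that \eqref{St} says that $\delta(x)/(\a_H,x)^{m_H}$ is quasi-invariant at $H$. Two terms have the same pole on $H$ exactly when their roots lie in one plane with $\a_H$. Hence each of the two systems holds if and only if it holds in every plane.

\begin{theorem}[\cite{CFV}; see also \cite{FJ}]\label{CFVthm}
The Baker--Akhiezer function exists if and only if both \eqref{St} and \eqref{locus} hold. In this case
$$
\Phi(\lambda,x):=\delta(x)\Psi(\lambda,x)=\mathcal P(\lambda,x)e^{(\lambda,x)},
$$
where $\mathcal P$ is a polynomial symmetric in $\lambda$ and $x$. It is the sum of $\delta(\lambda)\delta(x)$ and of terms of bidegrees $(j,j)$, $j<\deg\delta$. For every homogeneous $p\in Q_m$ there is a differential operator $L_p$ in $x$, with coefficients in $S[\delta^{-1}]$ and principal part $p(\partial_x)$, such that $L_p\Phi=p(\lambda)\Phi$. This operator is homogeneous of degree $-\deg p$.
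\end{theorem}

We will see that \eqref{St} implies \eqref{locus}. So we call $(\A,m)$ a {\it BA configuration} if it satisfies \eqref{St}.

\begin{example}[\cite{CFV98}, \cite{CFV}]
The configuration $A_N(k)$, $k\ge2$, has the normals
$$
e_i-e_j\ \text{ of multiplicity }k,\qquad e_i-\sqrt k\,e_{N+1}\ \text{ of multiplicity }1\qquad(i,j\le N).
$$
Let $n>l\ge0$ be integers and $k=\frac{2n+1}{2l+1}$. For $N\ge3$ assume that $k$ is an integer. The configuration $C_N(n,l)$ has the normals
$$
e_i\pm e_j,\qquad e_i,\qquad e_N,\qquad e_i\pm\sqrt k\,e_N\qquad(i,j<N)
$$
of multiplicities $k$, $n$, $l$, $1$, respectively. Note that $A_2(k)=C_2(k,0)$. Every plane of these configurations is Coxeter or of type $C_2$, and they are BA configurations. For $N\ge3$ the hyperplanes which are not mirrors are exactly those involving $\sqrt k$.
\end{example}

In a non-degenerate plane the roots can be written as $\a_j=(-\sin\f_j,\cos\f_j)$, where the $\f_j$ are distinct modulo $\pi$. The identities \eqref{St} then become
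\begin{equation}\label{cot}
\sum_{i\ne j}m_i\cot^{2s-1}(\f_j-\f_i)=0,\qquad 1\le s\le m_j.
\end{equation}

\begin{proposition}\label{real}
Every BA configuration is real.
\end{proposition}

\begin{proof}
Suppose that a plane is degenerate. Its roots are $\pm(\a+t_j\nu)$, where $\nu$ spans the radical, and \eqref{St} gives $\sum_{i\ne j}m_i/(t_j-t_i)=0$. Multiplying by $m_jt_j$ and summing over $j$, we get $\sum_{i<j}m_im_j=0$, which is false.

In a non-degenerate plane choose $j$ with maximal $\im\f_j$. The numbers $\im\cot z$ and $\im z$ have opposite signs. So \eqref{cot} with $s=1$ shows that all $\f_i$ have the same imaginary part. Thus every plane is real, and the bilinear form is real on the real span $E$ of all the roots.

Let $\xi\in E^*$ vanish on no root, and put $v(\xi)=\sum_Hm_H\a_H/\xi(\a_H)$. Then
\begin{equation}\label{vv}
(v(\xi),v(\xi))=\sum_H m_H^2/\xi(\a_H)^2 .
\end{equation}
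Indeed, the cross terms from each plane form a rational function of negative degree, which has no poles by \eqref{St} and therefore vanishes. Fix a norm on $E$. By \eqref{vv} there is $c>0$ such that $(v,v)\ge c\|v\|^2$ for all $v=v(\xi)$.

A generic $v\in E$ is of this form. To see this, write $v$ as a positive combination of a basis of roots, and choose a chamber in $E^*$ on which these roots are positive. The function $\sum m_H\log|\xi(\a_H)|-\xi(v)$ attains its maximum in this chamber, and $v=v(\xi)$ at the maximum. Hence the form is positive definite on $E$, and the statement follows.
\end{proof}

\section{Planar configurations and mirrors}\label{planar}

Consider a real planar configuration of lines with angles $\f_j$ and multiplicities $m_j$. Put
$$
M=\sum_jm_j,\qquad f=\prod_j\sin^{m_j}(\f-\f_j),\qquad u_m=\sum_j\frac{m_j(m_j+1)}{\sin^2(\f-\f_j)}.
$$
Near $\f_j$ we use the coordinate $t=\f-\f_j$. The identities \eqref{St} say that $f/t^{m_j}$ has no odd terms below $t^{2m_j+1}$. The identities \eqref{locus} say the same about $u_m$.

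\begin{proposition}\label{darboux}
If \eqref{St} holds, then
\begin{equation}\label{ode}
f''=(u_{m^{(1)}}-M^2)f,
\end{equation}
and both $m$ and $m^{(1)}$ are locus configurations.
\end{proposition}

\begin{proof}
Let $w=f'/f$. By \eqref{cot} the periodic function $w^2-\sum m_j^2/\sin^2(\f-\f_j)$ has no poles. It tends to $-M^2$ as $\im\f\to\pm\infty$, so it is constant. Therefore
$$
w^2+w'=u_{m^{(1)}}-M^2,\qquad w^2-w'=u_m-M^2.
$$
Near $\f_j$ the odd part of $w$ is $m_j/t+O(t)$, and its even part is $ct^{2m_j}+O(t^{2m_j+2})$. Hence the odd part of $w^2\pm w'$ is $(2m_j\pm2m_j)ct^{2m_j-1}+O(t^{2m_j+1})$, as required.
\end{proof}

The following converse is an argument of Levinson type. It is false without the reality assumption.

\begin{theorem}\label{levinson}
Every real locus configuration is a BA configuration.
\end{theorem}

\begin{proof}
It is enough to treat a plane. Consider the equation $\psi''=(u_m-\kappa^2)\psi$ with $\kappa>0$. The locus conditions imply that all its solutions are meromorphic \cite{DG}. More precisely, near $\f_j$ the function $t^{m_j}\psi$ is holomorphic and has no odd terms below $t^{2m_j+1}$, and $\psi=O(t^{m_j+1})$ if $t^{m_j}\psi$ vanishes at $t=0$. So it suffices to show that $1/f$ is a solution for $\kappa=M$.

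Put $z=e^{2i\f}$ and $z_j=e^{2i\f_j}$. The points $z=0,\infty$ are regular singular, with exponents $\pm\kappa/2$. Let $\psi_\kappa=e^{i\kappa\f}R_\kappa(z)$ be the Frobenius solution at $z=0$ with $R_\kappa(0)=1$. Then $R_\kappa$ is a rational function,
$$
R_\kappa(z)=p_\kappa(z)\Big/\prod_j(z-z_j)^{m_j},
$$
and the exponents at infinity show that $\deg p_\kappa$ equals $M$ or $M-\kappa$. If $\deg p_M=0$, then $\psi_M$ is proportional to $1/f$ and we are done. Assume the contrary. Then $R_\kappa(\infty)\ne0$ for all $\kappa\ge M$.

The function $\overline{\psi_\kappa(\bar\f)}$ is a second solution. Computing the Wronskian of the two solutions as $\im\f\to+\infty$, we find that for real $\f$
$$
|\psi_\kappa|^2\,\frac{d}{d\f}\arg\psi_\kappa=\kappa\,\overline{R_\kappa(\infty)}\ne0 .
$$
Since the Wronskian is non-zero, $f\psi_\kappa$ has no real zeros, including at the points $\f_j$. Its argument is strictly monotone. Now $f\psi_\kappa$ is proportional to $e^{i(\kappa-M)\f}p_\kappa(z)$. So the increment of the argument over $[0,\pi]$ is
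\begin{equation}\label{wind}
\pi(\kappa-M)+2\pi\nu\ne0,
\end{equation}
where $\nu$ is the number of zeros of $p_\kappa$ in the unit disc. As $p_\kappa$ has no zeros on the unit circle, $\nu$ does not depend on $\kappa\ge M$.

Let us compute $\nu$ for large $\kappa$. By the Frobenius recursion, the Taylor coefficients of $R_\kappa-1$ are rational functions of $\kappa$ vanishing at $\kappa=\infty$. Hence $p_\kappa$ is holomorphic in $1/\kappa$ and tends to $\prod(z-z_j)^{m_j}$. Write $R_\kappa=\sum_{s\ge0}a_s(\f)\kappa^{-s}$. Then $a_0=1$ and $2ia_{s+1}'=u_ma_s-a_s''$. By induction, near $\f_j$ we have
$$
a_s=\frac{(m_j+s)!}{s!\,(m_j-s)!}\Big(\frac i{2t}\Big)^s+O(t^{1-s}),\qquad s\le m_j .
$$
The function $t^{m_j}R_\kappa$ is jointly holomorphic in $t$ and $1/\kappa$. It follows that for $t=\tau/\kappa$ the function $\tau^{m_j}R_\kappa$ tends locally uniformly to $\tau^{m_j}y_{m_j}(i/\tau)$. Here
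$$
y_n(x)=\sum_{s=0}^n\frac{(n+s)!}{s!\,(n-s)!}\Big(\frac x2\Big)^s
$$
is the Bessel polynomial. Its zeros have negative real parts \cite{Gr}. So the $m_j$ zeros of $p_\kappa$ near $z_j$ satisfy $\im\f<0$, that is $|z|>1$. Thus $\nu=0$, and \eqref{wind} fails for $\kappa=M$.
\end{proof}

We return to arbitrary rank.

\begin{theorem}\label{descent}
Let $(\A,m)$ be a BA configuration. Then every $m^{(j)}$ is a BA configuration. If $H\in\A$ and $s_H$ preserves $m^{(j)}$ for some $j\le m_H$, then $H$ is a mirror of $m$. In particular, $H$ is a mirror if all hyperplanes of larger multiplicity are orthogonal to it, or if there are none.
\end{theorem}

\begin{proof}
Both claims can be checked in planes, and by induction we may take $j=1$. The first claim follows from Propositions \ref{real}, \ref{darboux} and Theorem \ref{levinson}. For the second, let $H$ be the line $\f=0$. If $u_{m^{(1)}}$ is even, then $f(\f)$ and $f(-\f)$ both solve \eqref{ode} and vanish at $0$. The exponents at $0$ are $m_H$ and $1-m_H$, so these two solutions are proportional. Hence $s_H$ preserves $m$.
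\end{proof}

Next we collect the facts about angles which we will need. A {\it gap} is the angle between two adjacent lines of a plane. It is {\it light} if both lines are light. By Theorem \ref{descent}, a plane with $v$ lines and no heavy line has all gaps equal to $\pi/v$.

\begin{lemma}\label{gaps}
Consider a planar BA configuration with $v$ lines.
\begin{enumerate}
\item If $v=2$, the lines are orthogonal. If $v\ge3$, all gaps are less than $\pi/2$.
\item If there is a heavy line, every light gap is less than $\pi/\min(v,6)$.
\item Let $T$ be a mirror of multiplicity $a$, and let $L$ be an adjacent light line at an angle $\f<\pi/2$. Let $\mu$ be the total multiplicity of the lines other than $T$, $L$, $s_TL$. Then
$$
\tan^2\f\le\frac{2a+1}{2\mu+1}.
$$
Equality holds if and only if no such line exists or the only one is orthogonal to $T$. In particular, equality holds for $\mu\le1$.
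\item Suppose that there are exactly three heavy lines, and that $T$ has maximal multiplicity. Then either $v=3$ and the multiplicities are equal, or both angles between $T$ and the neighbouring heavy lines contain light lines.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that a gap is at least $\pi/2$. At one of its sides all terms of \eqref{cot} have the same sign. So they all vanish, and $v=2$.

(2) Write \eqref{ode} as $f''+Kf=0$, and let $a\ge2$ be the largest multiplicity. Let $\f_j$ be a light line and $\Sigma=\sum_{i\ne j}m_i/\sin^2(\f_j-\f_i)$. By \eqref{cot}, $f$ is proportional to $t-(1+3\Sigma)t^3/6+O(t^4)$, so $K(\f_j)=1+3\Sigma$. Also $M^2-K(\f_j)\le(a-1)\Sigma$. Let $v_0=\min(v,6)$. If $K(\f_j)\le v_0^2$, we obtain
$$
(v_0+a-1)^2\le M^2\le v_0^2+(a-1)(v_0^2-1)/3 .
$$
This gives $2v_0+1\le(v_0^2-1)/3$, which is false for $v_0\le6$. So $K>v_0^2$ at both ends of a light gap. Since $K$ is concave, $K>v_0^2$ on the whole gap, and Sturm's comparison theorem applies.

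(3) Measure angles from $T$, write \eqref{cot} at $L$, and use the symmetry. This gives
$$
(2a+1)\cot\f-\tan\f=\sum_i m_i\frac{\sin2\f}{\sin^2\f_i-\sin^2\f},
$$
where the sum is over the remaining lines. Each fraction is at least $2\tan\f$, with equality only for $\f_i=\pi/2$.

(4) The line $T$ is a mirror. So the other heavy lines $H_1,H_2$ have the same multiplicity and make the same angle $\f$ with $T$. The angle $\theta=\pi-2\f$ between them is acute, by (1) applied to $m^{(1)}$. Suppose that all light lines lie inside this angle. The identity \eqref{cot} for $m^{(1)}$ at $H_1$ reads
$$
(m_T-1)\cot\f=(m_{H_2}-1)\cot\theta,
$$
so $\cot\f\le\cot\theta$. Subtracting it from the identity for $m$, we get $\cot\f=\cot\theta+\sum\cot\psi$. Here $\psi\in(0,\theta)$ runs over the angles from $H_1$ to the light lines. Hence there are no light lines, and $m_T=m_{H_2}$.
\end{proof}

We say that a planar BA configuration has {\it type $(a;r)$} if it consists of a line of multiplicity $a\ge1$ and $r$ further light lines. The first line is a mirror, so the sequence of gaps, read from this line, is palindromic. Lemma \ref{gaps}(3) gives the gaps for $r=2,3$:
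\begin{align}
(a;2):&\quad(\f,\theta,\f),&&\tan^2\f=2a+1,\quad\cos\theta=\tfrac a{a+1},\quad\cot\theta=a\cot\f;\label{a2}\\
(a;3):&\quad(\f,\theta,\theta,\f),&&\tan^2\f=\cot^2\theta=\tfrac{2a+1}3.\label{a3}
\end{align}
In general \eqref{ode} shows that $f$ is proportional to $\sin^a\f\;C_r^{(a)}(\cos\f)$, where $C_r^{(a)}$ is the Gegenbauer polynomial \cite[Section 4.7]{Sz}. For $a\ge2$ the potential $a(a-1)/\sin^2\f$ decreases towards $\pi/2$. Sturm's theorem therefore shows that the gaps $(\theta_0,\theta_1,\theta_2,\theta_1,\theta_0)$ of type $(a;4)$ satisfy $\theta_2<\theta_1$.

\section{Configurations of rank three}\label{three}

In this section $(\A,m)$ is an irreducible BA configuration in $\R^3$. We draw it on the unit sphere and refer to the great circles as {\it lines}. They cut the sphere into {\it vertices}, {\it edges} and {\it chambers}. (Spherical triangulations were used for a different classification of line arrangements in \cite{Pa}.)

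The lines through a vertex form a planar BA configuration, and their number is the {\it valency}. A vertex of valency two is a {\it double point}. A vertex is {\it regular} if it lies on no heavy line. A line is a {\it local mirror} at a vertex if it is a mirror of the corresponding plane. We will use the formula
\begin{equation}\label{coslaw}
\cos C=-\cos A\cos B+\sin A\sin B\cos|AB|
\end{equation}
for a spherical triangle $ABC$.

\begin{lemma}\label{triangles}
Every chamber is a triangle with no obtuse angle and at most one right angle. All edges are shorter than $\pi/2$, and no edge joins two double points.
\end{lemma}

\begin{proof}
By Lemma \ref{gaps}(1) there are no obtuse angles. A spherical polygon with this property has at most three sides. Suppose that a chamber has right angles at two vertices of a line $L$. These are double points, and the third vertex is a pole $P$ of $L$. The next chamber along $L$ again has the vertex $P$ and a side on $L$, so it has two right angles too. Continuing, we see that all lines other than $L$ pass through $P$. This contradicts irreducibility. The bound on edges follows from \eqref{coslaw}.
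\end{proof}

If there are no heavy lines, the configuration is Coxeter by Theorem \ref{descent}. So assume that heavy lines exist. They support the BA configuration $m^{(1)}$ and cut the sphere into {\it cells}. A cell is a hemisphere, a lune or a triangle, and it has no obtuse angles. We call its sides {\it walls} and its vertices {\it corners}. Any other vertex on a wall of multiplicity $a$ has type $(a;r)$ for some $r$.

A cell is {\it admissible} if it has the following two properties:
\begin{itemize}
\item its walls of multiplicity at least $3$ are mirrors;
\item its walls are local mirrors at all vertices of its boundary, except possibly at one corner.
\end{itemize}
A chamber is {\it light} if its three sides are light.

\begin{proposition}\label{light}
If an admissible cell $F$ contains a light chamber, then the configuration is $C_3(1,0)$.
\end{proposition}

\begin{proof}
By Lemma \ref{gaps}(2), the angle of a light chamber at a vertex of valency $v$ is at most $\pi/\min(v,6)$. The sum of the angles exceeds $\pi$. So the valencies are $2,3,v$ with $3\le v\le5$.

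Each of these vertices lies on at most one heavy line. Indeed, if there are exactly two, they are orthogonal local mirrors, and a light gap then requires six lines. If there are three, the two light lines are not adjacent by Lemma \ref{gaps}(4).

Let $XYZ$ be a light chamber with the double point $X$. Then $\angle Y+\angle Z>\pi/2$. By \eqref{a2}, \eqref{a3} and Lemma \ref{gaps}(2), up to exchanging $Y$ and $Z$ one of the following holds:
\begin{itemize}
\item[(A)] $Y$ is regular of valency $3$, and $Z$ has type $(a;r)$ with $a\ge2$ and $r\in\{2,3,4\}$;
\item[(B)] $Y$ is regular of valency $4$, and $Z$ has type $(2;2)$;
\item[(C)] both $Y$ and $Z$ have type $(2;2)$;
\item[(D)] all three vertices are regular.
\end{itemize}
Let $Y'$ and $Z'$ be the other neighbours of $X$ on the lines $XY$ and $XZ$. Let $YZU$ be the second chamber at the edge $YZ$. All these chambers lie in $F$. Denote by $\theta,\theta',\theta''$ the angles at $Z$ of $XYZ$, $YZU$, $XY'Z$, and by $\eta$ the angle of $XY'Z$ at $Y'$.

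If $Y$ is regular, the reflection in $XY$ takes $Z$ to $Z'$. So $XYZ'$ is a light chamber congruent to $XYZ$. In this case \eqref{coslaw} gives
\begin{equation}\label{nbr}
\cos\angle U=\cos\angle Y\,\frac{\sin(\theta'-\theta)}{\sin\theta},\qquad
\cos\eta=\cos\angle Y\,\frac{\sin\theta''}{\sin\theta}.
\end{equation}
If moreover $Z$ has type $(a;2)$, then \eqref{a2} turns this into
\begin{equation}\label{nbr2}
\cos^2\angle U=\frac{(a-1)^2}{2(a+1)}\cos^2\angle Y,\qquad\cos^2\eta=\frac{a+1}2\cos^2\angle Y .
\end{equation}

\medskip
{\it Case} (A), $r=4$. If $ZY'$ is heavy, then $\theta=\theta_1>\theta_2=\theta'$, and $\angle U$ is obtuse. Otherwise $XY'Z$ is a light chamber with a vertex of valency $5$, so $\eta=\pi/3$. Then $\theta''=\theta$ by \eqref{nbr}, whereas $\{\theta,\theta''\}=\{\theta_1,\theta_2\}$. So this case does not occur.

\medskip
In the rest of case (A) we have $\theta>\pi/6$. Thus $a\le6$ for $r=2$, and $a\le3$ for $r=3$. The corresponding values of $\theta$ are distinct from each other and from $\pi/3,\pi/4,\pi/5$. Hence $Z'$ has the same type as $Z$.

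\medskip
{\it Case} (A), $r=3$. Suppose that $ZY'$ is heavy. Then $\theta''=\pi/2-\theta\ne\theta$, so $Z'Y'$ is heavy too, and $Y'$ is a corner of $F$ with the angle $2\eta$. By \eqref{nbr} and \eqref{a3}, $\cos2\eta=(2a-5)/6$. For $a=2$ this angle is obtuse. For $a=3$ both walls are mirrors, so $2\cos2\eta=1/3$ would have to be an algebraic integer. Both are impossible.

So $ZY'$ is light. Then $\theta''=\theta$, $\theta'=\pi/2-\theta$, and $XY'Z$ is a light chamber congruent to $XYZ$. By \eqref{nbr}, $\tan^2\angle U$ equals $23$ for $a=2$ and $13/2$ for $a=3$. This angle is a gap between the wall through $Z$ and a light line. It occurs at both neighbours of $Z$ on this wall, and at one of them the wall is a local mirror. But by Lemma \ref{gaps}(3) the squared tangent is either $2a+1$ or at most $(2a+1)/3$, a contradiction.

\medskip
{\it Case} (A), $r=2$. Now $Y'$ is a corner between two walls $T=ZY'$ and $T'=Z'Y'$ of multiplicity $a$. By \eqref{nbr2}, $\cos2\eta=(a-3)/4$. Hence $a\ge3$, and both walls are mirrors. So the rational number $2\cos2\eta$ is an integer, which gives $a\in\{3,5\}$.

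If $a=5$, then $\tan^2\angle U=2$. In Lemma \ref{gaps}(3) at $U$ we then have $\mu\le2$ and strict inequality. So $U$ has type $(5;4)$. But $C_4^{(5)}(x)$ is proportional to $224x^4-84x^2+3$, which does not vanish at $x^2=1/3$.

So $a=3$ and $T\perp T'$. We have $\tan^2\angle U=7$, so $U$ has type $(3;2)$ and the triangle $YZU$ is isosceles. The next chamber $\tilde XYU$ at $Y$ is therefore congruent to $XYZ$, with a double point $\tilde X$ on the line $XY$. The second chamber at the edge $\tilde XU$ has its other sides on $XY$ and $T$, so its third vertex is $-Y'$. These five chambers tile the lune between $T$ and $XY$. The same applies between $T'$ and $XY$. Since $T$ and $T'$ are mirrors, the whole configuration is determined.

\medskip
{\it Case} (B). By \eqref{nbr2}, $\tan^2\angle U=11$. This is a gap between a wall of multiplicity $2$ and a light line. The congruent chamber $XYZ'$ gives a second vertex with such a gap. At one of the two vertices the wall is a local mirror, contrary to Lemma \ref{gaps}(3).

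\medskip
{\it Case} (C). Choose orthonormal coordinates in which $X,Y,Z,Y',Z'$ are proportional to
$$
(1,0,0),\quad(y,1,0),\quad(z,0,1),\quad(y',-1,0),\quad(z',0,-1).
$$
The angles at $Y$ of $XYZ$ and $XYZ'$ have cotangents $z/\sqrt{1+y^2}$ and $z'/\sqrt{1+y^2}$, and similarly at $Z$. From \eqref{a2} we get $y=z=2$ and $y'=z'=1$. The consecutive lines $YZ'$, $XZ'$, $Y'Z'$ at $Z'$ have the normals $(1,-2,1)$, $(0,1,0)$, $(1,1,1)$. The first is a wall of multiplicity $2$. The second makes an angle $\f$ with it, where $\tan^2\f=1/2$, and the third is orthogonal to it. If the wall is a local mirror at $Z'$, then equality holds in Lemma \ref{gaps}(3), and $2\mu+1=10$. This is impossible. The same argument applies at $Y'$, which contradicts admissibility.

\medskip
{\it Case} (D). The adjacent chambers are light and congruent to $XYZ$. In the only surviving instance of (A)--(C) there is an angle with cosine $3/4$. So the adjacent chambers are again as in (D). Hence all chambers in $F$ are light, which is absurd.

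\medskip
We have shown that at most one configuration satisfies the hypothesis. The configuration $C_3(1,0)$ does, with the light chamber $0<x_1<\sqrt3\,x_3<x_2$.
\end{proof}

Now let $F$ be a cell which is crossed by light lines and has no light chambers. We assume that $F$ has a right angle if it is a triangle. The parts of the light lines in $F$ are called {\it chords}. A vertex on a wall which is not a corner and carries only one chord is a double point.

\begin{lemma}\label{wheel}
If $F$ has an interior vertex, then the configuration is Coxeter of type $B_3$.
\end{lemma}

\begin{proof}
Each chamber at the interior vertex $Y$ has its third side on a wall. So these chambers fill $F$, and every boundary vertex carries exactly one chord. Since double points are not adjacent, $F$ is not a hemisphere, and each wall has at most one vertex other than corners. If $F$ were a lune, then $Y$ would be a double point adjacent to a double point.

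So $F$ is a triangle, and its chords are three perpendiculars dropped from the corners. Two different perpendiculars from a point to a line exist only if the point is a pole of the line. As $F$ has a right angle, it follows that $F$ is an octant. The six chambers are right triangles with the angle $\pi/3$ at $Y$, and adjacent ones are congruent. So the chords bisect the angles of $F$. The walls are mirrors by Theorem \ref{descent}, and their multiplicities are equal by Lemma \ref{gaps}(3).
\end{proof}

Suppose that $F$ has no interior vertices. Then its chambers form a chain in which neighbours share a chord, and we call $F$ a {\it strip}. The two end chambers are called {\it ears}. They contain corners $P$ and $P'$ which carry no chords. Thus a strip is a lune or a triangle, and in the latter case we denote the third corner by $E$.

An end of a chord is {\it free} if it carries no other chord. A free end is either $E$ or a double point. The chord of an ear has a free end. If a chord lies between two others at one of its ends, then its other end is free.

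Suppose that the walls through $P$ are mirrors, so that their angle is $\pi/q$ for an integer $q$. Suppose also that the chord of the ear at $P$ ends at a double point $R_0$. Then $q\ge3$ and $d=|PR_0|<\pi/2$ by Lemma \ref{triangles}. Fold the line containing this chord into the lune between the two walls, using the dihedral group they generate. We obtain a broken line $R_0R_1\ldots R_q$ made of segments of light lines, with vertices alternately on the two walls. Its angle $\vartheta_j$ with the wall at $R_j$ and the position of $R_j$ are given by
\begin{equation}\label{zig}
\cos\vartheta_j=\cos d\,\sin\frac{j\pi}q,\qquad\cot|PR_j|=\cot d\,\cos\frac{j\pi}q .
\end{equation}

\begin{lemma}\label{zigzag}
Let $F$ be a strip whose walls through $P$ are mirrors. Assume that $F$ is a lune, or a triangle with a right angle at $P'$. Then the chord of the ear at $P$ ends at a double point, and the following hold.
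\begin{enumerate}
\item If $F$ is a triangle, then $E=R_J$ with $2\le J\le q/2$. Moreover, $J=q/2$ if and only if $|PE|=\pi/2$.
\item Every chord is a segment $R_{j-1}R_j$ or lies on the polar line of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a lune every free end is a double point. Let $F$ be a triangle. The ear at $P'$ has only one right angle. So the free end of its chord is $E$, and the other end $R$ is not a double point. Hence there are further chords, and the chord of the ear at $P$ does not end at $E$. Its free end is thus a double point.

No chord ends inside the wall $EP'$ or at $P'$. So the broken line can leave $F$ only at $E$, and $E=R_J$ for some $J$. Since $R_{J-1}=R$ is not a double point, $J\ge2$. The rest of (1) follows from \eqref{zig} and $|PE|\le\pi/2$.

The broken line cuts $F$ into triangles $R_{j-1}R_jR_{j+1}$ and the two ears. (In a lune, the last triangle is the image of the first under a symmetry of the configuration.) Any other chord issues from some $R_j$ and ends at a double point inside the edge $R_{j-1}R_{j+1}$ of such a triangle. There is at most one such chord at $R_j$, because double points are not adjacent. So $R_j$ has type $(a;3)$, and the chord is perpendicular to both walls.
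\end{proof}

\begin{proposition}\label{heavymirrors}
If all heavy lines are mirrors, then the configuration is Coxeter, $A_3(k)$ or $C_3(n,l)$.
\end{proposition}

\begin{proof}
We may assume that both heavy and light lines exist. The cells are the fundamental domains of the group $W$ generated by the reflections in the heavy lines. They are admissible, and triangular ones have a right angle. By Proposition \ref{light} and Lemma \ref{wheel} we may assume that a cell $F$ is a strip. Then $W$ has rank two or three.

{\it Suppose that $W$ has rank two or is reducible.} If $F$ is a triangle, it has at least two right angles, so we may take $P'$ to be one of them. Lemma \ref{zigzag} then gives $q\ge4$. Hence the wall $EP'$ is the polar line of $P$, and $J=q/2$. In either case let $l\ge0$ be the multiplicity of the polar line, and let $a_j$ be that of the wall through $R_j$. The number $a_j$ depends only on the parity of $j$, and it is constant for odd $q$. By Lemma \ref{zigzag}(2), the vertex $R_j$ has type $(a_j;2)$ for $0<j<q/2$. So \eqref{a2} and \eqref{zig} give
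\begin{equation}\label{e1}
2(a_j+1)\sin^2\frac{j\pi}q\,\cos^2d=1,\qquad0<j<q/2 .
\end{equation}
For even $q$, Lemma \ref{gaps}(3) at $R_{q/2}$ gives in addition
\begin{equation}\label{e2}
\tan^2d=\frac{2a_{q/2}+1}{2l+1}.
\end{equation}

Comparing $j=1,2$ in \eqref{e1} excludes $q=5$, and comparing $j=1,3$ excludes $q\ge7$. If $q=6$, then $a_1=3a_2+2\ge8$ and $(2l+1)(a_1-1)=4a_1+2$. So $a_1-1$ divides $6$, which is impossible. If $q=3$, then \eqref{e1} determines $d$, and we obtain $A_3(a_1)$. If $q=4$, then $\tan^2d=a_1=(2a_2+1)/(2l+1)$, and we obtain $C_3(a_2,l)$.

{\it Suppose that $W$ is irreducible of rank three.} Then $F$ has the angles $\pi/2,\pi/3,\pi/p$ with $p\in\{3,4,5\}$. Consider an ear $PR_0R_1$ at an acute corner $P$, with a double point $R_0$. Its area is less than that of $F$, so its angle at $R_1$ is less than $\pi/3$. By \eqref{a2}, either $R_1=E$ or $R_1$ carries at least three chords. In view of Lemma \ref{zigzag}, this shows that the other ear is not at the right angle. So the right angle of $F$ is at $E$.

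If $R_1\ne E$, the second chord at $R_1$ has a free end adjacent to $R_0$, and this end must be $E$. The third chord then ends inside the wall $EP'$. So the chord of the ear at $P'$ does not end at $E$ either, and the same description applies from $P'$. Hence $R_1$ carries exactly three chords, and the outer two are perpendicular to the walls through $E$. They bound a quadrilateral with three right angles. Its fourth angle, at $R_1$, must be obtuse. But this angle is less than $\pi/2$ by \eqref{a3}.

Therefore the chords of both ears end at $E$, and then so do all chords. Their other ends are double points, so the only chord is the altitude from $E$. Let $\psi$ be its angle with the wall joining $E$ to the corner of angle $\pi/3$. By \eqref{coslaw}, $\cot\psi=2\cos(\pi/p)$. By Lemma \ref{gaps}(3), $\cot^2\psi$ is a ratio of odd integers. So $p=3$, the chord is the axis of symmetry of $F$, and the configuration is Coxeter of type $B_3$.
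\end{proof}

It remains to remove the assumption on heavy lines.

\begin{theorem}\label{rank3}
An irreducible BA configuration of rank three is Coxeter, $A_3(k)$ or $C_3(n,l)$.
\end{theorem}

\begin{proof}
Let $H$ be a line of the largest multiplicity $\nu$ among those which are not mirrors. We need to exclude $\nu\ge2$. In the BA configuration $m^{(\nu-1)}$ all heavy lines are mirrors. By Theorem \ref{descent}, $H$ is not a mirror of it.

Suppose that $m^{(\nu-1)}$ is reducible or has rank two. Then all its lines pass through a point $P\in H$, except possibly the polar line of $P$. By Theorem \ref{descent}, $H$ is a local mirror of $m$ at every vertex other than $\pm P$. So $s_H$ preserves the multiplicities of all lines not passing through $P$. By irreducibility, one of these lines, $L\in\A$, is not the polar line. Subtract the identities \eqref{St} with $s=1$ at $L$ for $m$ and for its reflection:
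$$
\sum_{K\ni P}(m_K-m_{s_HK})\frac{(\a_L,\a_K)}{(\a_K,x)}=0,\qquad x\in L .
$$
The terms have distinct poles. So $m_K=m_{s_HK}$, except possibly for the single line through $P$ orthogonal to $L$. But exceptions come in pairs $K$, $s_HK$. Hence $H$ is a mirror, a contradiction.

So $m^{(\nu-1)}$ is $A_3(k)$ or $C_3(n,l)$ by Proposition \ref{heavymirrors}. Replacing $m$ with $m^{(\nu-2)}$, we may assume that $\nu=2$. The heavy lines now form this arrangement. Consider the cell $F$ given by
$$
x_1<x_2<x_3<\sqrt k\,x_4\qquad\text{or}\qquad0<x_1<x_2<\sqrt k\,x_3,
$$
respectively. It has a corner $P$ of angle $\pi/3$ or $\pi/4$, and a corner $P'$ of angle $\pi/2$. At its third corner $E$ the configuration $m^{(1)}$ is $A_2(k)$, and one of the walls through $E$ is the line of maximal multiplicity there.

By Theorem \ref{descent}, the walls through $P$ are mirrors and $F$ is admissible. By Lemma \ref{gaps}(4), a chord of $F$ issues from $E$. Our configuration is neither Coxeter nor $C_3(1,0)$, since it has a heavy line which is not a mirror. So Proposition \ref{light} and Lemma \ref{wheel} show that $F$ is a strip, with ears at $P$ and $P'$. Finally, $|PE|<\pi/2$ by Lemma \ref{triangles} applied to $m^{(1)}$. Lemma \ref{zigzag}(1) now gives $2\le J<q/2\le2$, a contradiction.
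\end{proof}

\section{Classification in arbitrary rank}\label{higher}

We first record the planes through the root $\beta=(e_1-\sqrt k\,e_0)/\sqrt{k+1}$ in the two deformed configurations of rank three. Here $e_0$ denotes the last basis vector. We list only planes with at least three lines.
\begin{itemize}
\item In $A_3(k)$ there are two such planes, both of type $A_2(k)$. Their heavy roots $(e_1-e_2)/\sqrt2$ and $(e_1-e_3)/\sqrt2$ have the product $1/2$.
\item In $C_3(n,l)$ there are two planes of type $A_2(k)$. Their heavy roots $(e_1\pm e_2)/\sqrt2$ are orthogonal. There is one more plane, of type $C_2(n,l)$, which contains $e_1$. For $l=0$ it has three lines, and then $n<k$.
\end{itemize}

\begin{theorem}\label{main}
An irreducible BA configuration of rank $N\ge3$ is Coxeter, $A_N(k)$ or $C_N(n,l)$. The same holds for an irreducible real locus configuration of rank $N\ge3$.
\end{theorem}

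\begin{proof}
The second claim follows from the first and Theorem \ref{levinson}. For the first, suppose that the hyperplane of some root $\beta$ is not a mirror, and choose a plane in which it is not a mirror. By irreducibility, some root lies outside this plane and is not orthogonal to it. Together they span an irreducible subconfiguration of rank three. By Theorem \ref{rank3}, $\beta$ is light and lies in a plane of type $A_2(k)$ with $k\ge2$.

Choose this $k$ as large as possible, and call the planes of type $A_2(k)$ through $\beta$ {\it ordinary}. Let $\Gamma$ be the set of their heavy roots $\a$, with signs chosen so that $(\a,\beta)=1/\sqrt{2k+2}$.

Consider an irreducible subconfiguration of rank three containing an ordinary plane. By Theorem \ref{rank3} and the maximality of $k$, it is $A_3(k)$ or $C_3(n,l)$ with the same $k$. It is spanned by $\beta$ and two elements of $\Gamma$. This has two consequences. First, the product of two distinct elements of $\Gamma$ is $1/2$ or $0$. Second, every root which is not orthogonal to the span of $\beta$ and $\Gamma$ lies in the span of $\beta$ and two elements of $\Gamma$. By irreducibility, this covers all roots.

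Suppose that all the products are $1/2$. Then $\beta$ and $\Gamma$ have the same Gram matrix as the corresponding roots of $A_{|\Gamma|+1}(k)$. Each triple $\beta,\a,\a'$ determines the subconfiguration which it spans. So we obtain $A_N(k)$.

Otherwise there are orthogonal roots $\a,\bar\a\in\Gamma$. Together with $\beta$ they span $C_3(n,l)$. Let $\Pi$ be its plane of type $C_2(n,l)$, which contains $\beta$ and the root $\epsilon=(\a+\bar\a)/\sqrt2$.

Take any other $\a'\in\Gamma$. Then $(\a',\epsilon)\ge0$. The span of $\Pi$ and $\a'$ is again $C_3(n,l)$, and we claim that $\epsilon$ plays the role of $e_1$ in it. For $n\ge2$ this holds because $\epsilon$ is the root of maximal multiplicity in $\Pi$ with $(\epsilon,\beta)>0$. For $(n,l)=(1,0)$ the only other candidate is $-(e_1+\sqrt3\,e_0)/2$, whose product with $\a'$ is negative.

Hence $(\a',\epsilon)=1/\sqrt2$ and $\sqrt2\,\epsilon-\a'\in\Gamma$ for all $\a'\in\Gamma$. If $\a',\a''\in\Gamma$ are orthogonal, then the unit vector $(\a'+\a'')/\sqrt2$ has the product $1$ with $\epsilon$, so it equals $\epsilon$. Thus $\Gamma$ splits into orthogonal pairs with the sum $\sqrt2\,\epsilon$, and all other products are $1/2$. This is the Gram matrix of the corresponding roots of $C_N(n,l)$. As before, it determines the configuration.
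\end{proof}

\section{The Gorenstein property}\label{gor}

Note that $\delta^2S\subseteq Q_m\subseteq S$. So if $Q_m$ is finitely generated, then $S$ is a finite $Q_m$-module.

\begin{proposition}\label{canon}
Suppose that $Q_m$ is finitely generated and Cohen--Macaulay. Then it is Gorenstein if and only if \eqref{St} holds.
\end{proposition}

\begin{proof}
We realise the canonical module $\omega$ of $Q_m$ as the module of regular differential forms of top degree, which is compatible with localisation \cite{Ku}. As $Q_m$ is positively graded, it is Gorenstein if and only if $\omega$ is free.

Let $Q^H$ be the ring of polynomials which are quasi-invariant at $H$. Then $Q^H=\C[H][t^2,t^{2m_H+1}]$, where $t=(\a_H,x)$. Its canonical module is generated by $t^{-2m_H}dx$. The polynomial
$$
g_H=\prod_{K\ne H}\big((\a_K,x)(s_H\a_K,x)\big)^{2m_K}
$$
is $s_H$-invariant and satisfies $g_HQ^H\subseteq Q_m$. Hence $Q_m[g_H^{-1}]=Q^H[g_H^{-1}]$. Also $Q_m[\delta^{-2}]=S[\delta^{-1}]$. These localisations cover $\operatorname{Spec}Q_m$ in codimension one.

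Since $Q_m$ and $\omega$ are Cohen--Macaulay, a form $\rho\,dx$ generates $\omega$ if and only if it generates all these localisations. This means that $\rho$ is a unit of $S[\delta^{-1}]$ and each $(\a_H,x)^{2m_H}\rho$ is a unit of $Q^H[g_H^{-1}]$. Then $\rho$ must be a constant multiple of $\delta^{-2}$. The remaining condition is that each $\delta^2/(\a_H,x)^{2m_H}$ is quasi-invariant at $H$, which is equivalent to \eqref{St}.
\end{proof}

For a BA configuration the function $\Phi$ exists, by Theorem \ref{CFVthm} and Propositions \ref{real}, \ref{darboux}. The integral in the next proof is of the kind studied in \cite{FHV}.

\begin{lemma}\label{nonzero}
For every BA configuration we have $\Phi(0,0)\ne0$.
\end{lemma}

\begin{proof}
Take the roots to be real. For $\eta\in\R^N$ outside the hyperplanes put
$$
I(\lambda)=\int_{\R^N+i\eta}\frac{\Phi(\lambda,x)}{\delta(x)^2}\,e^{-(x,x)/2}\,dx .
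$$
By \eqref{St}, the integrand multiplied by $(\a_H,x)^{2m_H}$ is quasi-invariant at $H$. So the integrand has zero residue in the normal direction to $H$, and $I$ does not depend on $\eta$. Since $\Phi(0,x)=\Phi(0,0)$, it suffices to prove that $I(0)\ne0$.

Substituting $x=\lambda+y$, we get
$$
G(\lambda):=e^{-(\lambda,\lambda)/2}I(\lambda)=\int_{\R^N+i\eta'}\frac{\mathcal P(\lambda,\lambda+y)}{\delta(\lambda+y)^2}\,e^{-(y,y)/2}\,dy .
$$
Here $\eta'$ is any real vector such that $\eta'+\im\lambda$ lies outside the hyperplanes. Fix in each chamber a vector at distance at least $1$ from all hyperplanes. As $\eta'$ take the one from a chamber whose closure contains $\im\lambda$. Then $|\delta(\lambda+y)|\ge1$, so the entire function $G$ has polynomial growth. Thus $G$ is a polynomial.

Let $\lambda=it\xi$, where $\xi$ is real and outside the hyperplanes, and let $t\to+\infty$. The fraction tends to $1$, and $G(\lambda)\to(2\pi)^{N/2}$ by dominated convergence. Hence $G$ is this constant.
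\end{proof}

The second half of the next proof follows Etingof and Ginzburg \cite{EG}.

\begin{proposition}\label{CM}
For a BA configuration the ring $Q_m$ is finitely generated and Cohen--Macaulay.
\end{proposition}

\begin{proof}
We first show that $Q_m$ contains homogeneous polynomials whose only common zero is the origin. It is enough to treat an irreducible configuration in the span of its roots. In the Coxeter case we take the basic invariants. In rank two we take $(x,x)$ and $\delta^2$.

By Theorem \ref{main}, only $A_N(k)$ and $C_N(n,l)$ remain. For them we take the deformed power sums of \cite{SV},
$$
\sum_ix_i^s+k^{-1}(\sqrt k\,x_0)^s,
$$
where $x_0$ is the last coordinate, and $s$ is even in type $C$. They are quasi-invariant. Since the weights are positive, they have no common zero except the origin.

So $Q_m$ contains a homogeneous system of parameters $p_1,\ldots,p_N$ of $S$. It is a finite module over $R=\C[p_1,\ldots,p_N]$, of rank $D=\prod\deg p_i$.

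Write $\Phi=\sum_d\Phi_d$, where $\Phi_d$ has bidegree $(d,d)$. It is a symmetric tensor in $Q_{m,d}\otimes Q_{m,d}$, where $Q_{m,d}$ is the part of $Q_m$ of degree $d$. For $p\in Q_{m,e}$ we have
$$
L_p\Phi_d=p(\lambda)\Phi_{d-e}.
$$
Take $d=e$. Since $\Phi_0\ne0$ by Lemma \ref{nonzero}, we see that $p$ lies in the span of the first tensor factors of $\Phi_e$. So all the tensors $\Phi_d$ are non-degenerate.

Let $\xi$ be a linear functional on $Q_{m,d}$ which vanishes on the ideal $(p_1,\ldots,p_N)$. Apply it to $\Phi_d$ in the variable $\lambda$. The resulting polynomial $u(x)$ determines $\xi$ and satisfies $L_{p_i}u=0$ for all $i$. The principal symbols of this system are the $p_i$. So near a generic point its solution space has dimension at most $\dim S/(p_1,\ldots,p_N)=D$. Hence $Q_m$ is generated over $R$ by at most $D$ elements, and it is free.
\end{proof}

\begin{theorem}\label{equiv}
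For a configuration $(\A,m)$ in $\C^N$ the following are equivalent:
\begin{enumerate}
\item the Baker--Akhiezer function exists;
\item $Q_m$ is a finitely generated Gorenstein algebra;
\item $(\A,m)$ is a real locus configuration;
\item the identities \eqref{St} hold.
\end{enumerate}
If they hold, then every irreducible component of rank at least three is in the list \eqref{list}.
\end{theorem}

\begin{proof}
Conditions (3) and (4) are equivalent by Propositions \ref{real}, \ref{darboux} and Theorem \ref{levinson}. They are then equivalent to (1) by Theorem \ref{CFVthm}. Conditions (2) and (4) are equivalent by Propositions \ref{canon} and \ref{CM}. The last claim is Theorem \ref{main}.
\end{proof}

For Coxeter configurations the Gorenstein property is the theorem of \cite{EG}. For planar configurations with at most one heavy line the equivalence of (1) and (2) is due to \cite{FJ}. Theorem \ref{equiv} also gives the following link with logarithmic vector fields, in the direction of \cite{AEFY}.

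\begin{corollary}
If $Q_m$ is a finitely generated Gorenstein algebra, then the arrangement $\A$ is free.
\end{corollary}

\begin{proof}
Coxeter arrangements, arrangements of rank two, supersolvable arrangements and products of free arrangements are free \cite{OT}. After rescaling the last coordinate, $A_N(k)$ becomes the braid arrangement. In the same way $C_N(n,l)$ becomes the arrangement $B_N$, with one coordinate hyperplane removed if $l=0$. These arrangements are supersolvable.
\end{proof}

\section{Concluding Remarks}

On the plane, Theorem \ref{descent} shows that every BA configuration has dihedral symmetry and is built up one multiplicity at a time. In the examples of \cite{Mu}, \cite{FJ} all heavy lines are mirrors. We have not proved that this is always so. A counterexample would give two eigenfunctions of a trigonometric P\"oschl--Teller operator with integer parameters, one of which vanishes at all zeros of the other. This is an arithmetic question about Jacobi polynomials. The proof of Theorem \ref{rank3} does not depend on its answer.

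Non-real locus configurations exist in higher rank \cite{CFV}. By Theorem \ref{equiv}, their quasi-invariants never form a finitely generated Gorenstein algebra. Their classification remains open.

\end{document}
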